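\documentclass{article}
\usepackage{amssymb, amsmath}

\newcommand \la {\lambda}
\newcommand \M {{\cal M}}
\newcommand \Q {{\cal Q}}
\newcommand \Hyp {{\cal H}}
\newcommand \D {{\mathbb D}}
\newcommand \C {{\mathbb C}}
\newcommand \SL {SL(2,{\mathbb R})}
\newcommand \tr {{\rm tr}\,}
\newcommand \Proof {\noindent{\bf Proof.} }
\newcommand \Endproof {\hfill$\square$\medskip}

\newtheorem {lemma} {Lemma}
\newtheorem {theorem} {Theorem}
\newtheorem {proposition} {Proposition}

\begin{document}

\title{Exact rates of mixing and absence of a uniform spectral gap
for the Teichm\"uller flow.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}

Veech's space of zippered rectangles over the hyperelliptic Rauzy class on $m$
symbols is a cyclic cover, of degree $m-1$, of a component of a stratum. We
compute the exact rate of mixing of the Teichm\"uller flow on all but at most
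four eigenspaces of the deck group (Theorem \ref{exact}). We also prove that
Masur--Veech measures have no uniform spectral gap: the rate of mixing is
$O(1/g)$ on the hyperelliptic components of genus $g$ (Theorem \ref{hyp}), and
$O(1/\sqrt n)$ on the moduli space of surfaces of a given genus with $n$
punctures (Theorem \ref{punct}).

\end{abstract}

\section{Introduction.}

The Teichm\"uller flow mixes exponentially, and our subject is the value of the
exponent. The first four subsections describe the objects involved. The results
are stated in the fifth.

\subsection{The Teichm\"uller flow and its rate of mixing.}

Let $\M$ be the area one locus in a connected component of a stratum of abelian
differentials, or of quadratic differentials with at most simple poles. Poles
are labelled. The group $\SL$ acts on $\M$. The letter $\mu$ stands for the
Masur--Veech probability measure, unless another ergodic $\SL$-invariant
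probability measure is specified.

For $x\in\M$, let $\omega$ be the abelian differential of $x$, or a local square
root of its quadratic differential. The rotation $r_\theta$ multiplies $\omega$
by $e^{i\theta}$. The Teichm\"uller flow $P^t={\rm diag}(e^t,e^{-t})$ replaces
$\omega$ by $\omega\cosh t+\overline\omega\sinh t$. For a point
$z=e^{2i\theta}\tanh t$ of the unit disc $\D$, set
\begin{equation}
\label{disc}
x_z=r_\theta P^t r_{-\theta}\,x.
\end{equation}
The differential of $x_z$ is $(\omega+z\overline\omega)/\sqrt{1-|z|^2}$. The map
$z\mapsto x_z$ is the {\it Teichm\"uller disc} of $x$. For fixed $z$, the map
$x\mapsto x_z$ preserves $\mu$.

Write
$$
C_t(\phi,\psi)=\int \phi\circ P^t\cdot\overline\psi\,d\mu-
\int\phi\,d\mu\int\overline\psi\,d\mu .
$$
The {\it rate of mixing} $\delta(\M)$ is the supremum of the numbers $\delta$
such that $C_t(\phi,\psi)=O(e^{-\delta t})$, as $t\to+\infty$, for all smooth
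compactly supported $\phi,\psi$.

\subsection{The foliated Laplacian.}

Give $\D$ the hyperbolic metric of curvature $-1$, so that
$$
\Delta u=(1-|z|^2)^2\,\partial\overline\partial u,\qquad
|\nabla u|^2=\frac{(1-|z|^2)^2}2\left(|\partial u|^2+|\overline\partial u|^2\right).
$$
For a rotation invariant function $u$ on $\M$, the quantities $\Delta u$ and
$|\nabla u|$ are computed along Teichm\"uller discs. The {\it foliated Laplacian}
is the self-adjoint operator $-\Delta$ on the rotation invariant part of
$L_2(\M,\mu)$. It is a multiple of the Casimir operator, and its quadratic form
is $\int|\nabla u|^2d\mu$. We denote its min-max values by
$$
0=\la_0\leq\la_1\leq\la_2\leq\dots
$$
By a theorem of Avila and Gou\"ezel \cite{ag}, those below $1/4$ are eigenvalues.
The following relation to mixing is standard, cf.\ \cite{agy}, Appendix B.

\begin{proposition}
\label{gaprate}
If $\la_1<1/4$, then $\delta(\M)\leq 1-\sqrt{1-4\la_1}\leq4\la_1$.
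\end{proposition}

\Proof Let $\la_1<\la'<1/4$. By density, there is a smooth, compactly supported,
rotation invariant $\phi$ such that the spectral measure $\nu$ of
$\phi-\int\phi\,d\mu$ charges $[0,\la']$. We have
$C_t(\phi,\phi)=\int\Phi_s(t)\,d\nu(\la)$, where $s=\sqrt{1-4\la}$ and
$$
\Phi_s(t)=\frac1{2\pi}\int_0^{2\pi}
\left(e^{2t}\cos^2\theta+e^{-2t}\sin^2\theta\right)^{(s-1)/2}d\theta
$$
is the spherical function. For $s\in[0,1]$ it is at least $e^{-(1-s)t}$, and for
imaginary $s$ it is uniformly $O(te^{-t})$. Hence
$\delta(\M)\leq1-\sqrt{1-4\la'}$. \Endproof

\subsection{Zippered rectangles over the hyperelliptic Rauzy class.}

Let $m\geq4$ and put
$$
N=m-1,\qquad g=\lfloor m/2\rfloor .
$$
The Rauzy class of the permutation $(m,m-1,\dots,1)$ corresponds to the
hyperelliptic component $\Hyp^{hyp}(2g-2)$ if $m$ is even, and to
$\Hyp^{hyp}(g-1,g-1)$ if $m$ is odd \cite{kz}. We denote the area one locus of
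this component by $\Hyp_m$.

Every surface of $\Hyp_m$ has $N$ outgoing horizontal separatrices. Let
$\Omega_m$ be the space of surfaces of $\Hyp_m$ with one such separatrix marked.
The flow $P^t$ and the measure $\mu$ lift to $\Omega_m$. Up to null sets, the
result is the Teichm\"uller flow on Veech's moduli space of zippered rectangles
for our Rauzy class \cite{veech, boissy}, which is the flow described in
\cite{ab}, \S 1.3.

Dragging the marked separatrix continuously, we get an action on $\Omega_m$ of
the universal cover of $\SL$. The hyperelliptic involution identifies $\omega$
with $-\omega$, so the central element $r_\pi$ is a deck transformation of
$\Omega_m\to\Hyp_m$. We shall see in a moment that it has order $N$. Thus the
action factors through the $N$-fold cover $G$ of $PSL(2,{\mathbb R})$, and there
is a $G$-invariant decomposition
$$
L_2(\Omega_m,\mu)=\bigoplus_{j\in{\mathbb Z}/N{\mathbb Z}}V_j,\qquad
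V_j=\{\phi\;|\;\phi\circ r_\pi=e^{-2\pi ij/N}\phi\}.
$$
Let $\delta_j$ be the rate of mixing for observables $\phi,\psi\in V_j$. Then
$$
\delta_0=\delta(\Hyp_m),\qquad \delta_{-j}=\delta_j,\qquad
\delta(\Omega_m)=\min_j\delta_j .
$$
Formula (\ref{disc}) defines Teichm\"uller discs in $\Omega_m$ as well.

\subsection{Polynomial representation for the flow $P^t$.}

Take a surface in the hyperelliptic component, of any area, with a marked
outgoing separatrix. Its quotient by the hyperelliptic involution is a sphere.
There $\omega^2$ descends to a quadratic differential with $m+1$ simple poles
and one zero, which we place at infinity. In a suitable affine coordinate $\xi$,
this differential is
$$
\frac{d\xi^2}{p(\xi)},\qquad
p(\xi)=\xi^{m+1}+s_2\xi^{m-1}+s_3\xi^{m-2}+\dots+s_{m+1}.
$$
The coordinate is unique up to multiplication by an $N$-th root of unity. The
images of the $N$ outgoing separatrices approach infinity in the directions of
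the $N$-th roots of unity. We fix $\xi$ by requiring the marked one to have the
positive real direction.

Conversely, every such $p$ with simple roots defines a marked surface, namely
the curve $\eta^2=p(\xi)$ with the differential $d\xi/\eta$. So $\Omega_m$ is the
hypersurface of area one in the space of these polynomials, and the relative
periods of $d\xi/\eta$ are local holomorphic coordinates on that space.

If all roots of $p$ are multiplied by a number $c$ close to $1$, then $\omega$ is
multiplied by $c^{-N/2}$. Therefore $r_\theta$ multiplies the roots by
$e^{-2i\theta/N}$. In particular, $r_\pi$ has order $N$.

A {\it form of degree $j$} is a polynomial in $s_2,\dots,s_{m+1}$ that is
homogeneous of degree $j$ in the roots of $p$. The dimension $D(j)$ of the space
of these forms is the number of partitions of $j$ into parts from
$\{2,\dots,m+1\}$. They behave like modular forms of the small weight $2j/N$:

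\begin{proposition}
\label{weight}
Let $f$ be a form of degree $j$, let $w=2j/N$, and let $x\in\Omega_m$. Then
$$
f(r_\theta x)=e^{-iw\theta}f(x),\qquad f(x_z)=(1-|z|^2)^{w/2}F(z),
$$
where $F$ is holomorphic in $\D$.
\end{proposition}

\Proof The first identity follows from the action of $r_\theta$ on the roots.
Let $p_z$ be the polynomial of the differential $\omega+z\overline\omega$, marked
in the same way as $x_z$. The periods of this differential are holomorphic in
$z$, hence so is $F(z)=f(p_z)$. Passing to area one multiplies the differential
by $(1-|z|^2)^{-1/2}$, and the roots by $(1-|z|^2)^{1/N}$. \Endproof

\subsection{Formulation of the main results.}

\begin{theorem}
\label{exact}
Let $m\geq6$ and $2\leq j<N/2$. Then
$$
\delta_j=\delta_{-j}=\frac{2j}{m-1}.
$$
More precisely, $C_t(\phi,\psi)=O(e^{-2jt/N})$ for all smooth compactly supported
$\phi,\psi\in V_j$, and $O$ cannot be replaced by $o$. Every form $f$ of degree
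$j$ belongs to $V_j$ and satisfies, for all $t$, the identity
\begin{equation}
\label{cosh}
C_t(f,f)=(\cosh t)^{-2j/N}\int|f|^2d\mu .
\end{equation}
In particular, $\delta(\Omega_m)\leq4/(m-1)$.
\end{theorem}

Mixing is slow on the stratum itself too, and in many independent directions.

\begin{theorem}
\label{hyp}
For $m\geq4$ and $j\geq2$, the foliated Laplacian of $\Hyp_m$ satisfies
\begin{equation}
\label{sum}
\frac{\la_0+\la_1+\dots+\la_{D(j)-1}}{D(j)}\leq\frac{2j}{m-1}.
\end{equation}
Consequently, both hyperelliptic components of genus $g$ have the following
properties.
\begin{enumerate}
\item $\la_1\leq 16/(2g-1)$.
\item If $g\geq33$, the rate of mixing is at most $64/(2g-1)$.
\item For any $\epsilon\in(0,1/4)$ and all sufficiently large $g$, at least
$\exp\sqrt{\epsilon g}$ eigenvalues, counted with multiplicity, lie in
$[0,\epsilon]$.
\end{enumerate}
\end{theorem}

The principal stratum $\Q(1^{4g-4+n},-1^n)$ has full measure in the unit
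cotangent bundle of the moduli space of Riemann surfaces of genus $g$ with $n$
labelled punctures. The next theorem thus applies to the classical Teichm\"uller
geodesic flow.

\begin{theorem}
\label{punct}
For each $g\geq0$ there is a constant $C_g$ with the following property. Let
$n\geq5$, and let $\M$ be the stratum $\Q(1^{4g-4+n},-1^n)$ or, if $g=0$, any
stratum with $n$ simple poles. Then, for all $k\geq1$,
$$
\la_k\leq\frac{C_g\,k}{\sqrt n}.
$$
In particular, $\delta(\M)\leq 4C_g/\sqrt n$ as soon as $n>16C_g^2$.
\end{theorem}

{\bf Remark.} Exponential mixing is due to Avila and Bufetov \cite{ab} for the
induction map, and to Avila, Gou\"ezel and Yoccoz \cite{agy} for the flow. It was
extended to quadratic differentials in \cite{ar} and to all affine measures in
\cite{ag}; see also \cite{ham}. These proofs give no value for the exponent.

Yoccoz conjectured that $\la_1\geq1/4$ for all congruence covers of all
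components of strata of abelian differentials (\cite{magee}, Conjecture 1.3).
For each component, Magee \cite{magee} proved a positive lower bound that is
uniform over the levels prime to a fixed integer. Eigenfunctions lift to covers,
so Theorem \ref{hyp} shows that no positive constant can take the place of $1/4$
in the conjecture. Arbitrarily small gaps were known for specially constructed
closed orbits \cite{mws}.

\medskip

{\bf Remark.} The estimates of Theorems \ref{hyp} and \ref{punct} are one-sided:
we do not prove that the orders $1/g$ and $1/\sqrt n$ are sharp. Nor do we decide
whether the non-hyperelliptic components of strata of abelian differentials have
a uniform gap.

\section{Proof of Theorem \ref{exact}.}

\subsection{The mean value method.}

The proof rests on two lemmas. For $x\in\Omega_m$, let $\ell(x)$ be the length of
the shortest saddle connection.

\begin{lemma}
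\label{growth}
Every form $f$ of degree $j$ satisfies $|f|\leq C(f)\,\ell^{-2j/N}$ on
$\Omega_m$. The function $\max(\log|f|,0)$ is integrable, and
$f\in L_2(\Omega_m,\mu)$ if $j<N/2$.
\end{lemma}

For a smooth vector $u$ of a unitary representation of $G$, let $\|u\|_k$ be its
Hilbert Sobolev norm of order $k$ with respect to a fixed basis of the Lie
algebra.

\begin{lemma}
\label{decay}
Let $0<w<1$, and let $\sigma$ be a unitary representation of $G$ in which $r_\pi$
acts as the scalar $e^{i\pi w}$. Then, for smooth vectors $u,v$ and $t\geq0$,
$$
|\langle\sigma(P^t)u,v\rangle|\leq C(w)\,e^{-wt}\|u\|_2\|v\|_2 .
$$
\end{lemma}

Let us derive the Theorem. Put $w=2j/N$. Lemma \ref{decay} applies to the
representation $\sigma(h)\phi=\phi\circ h^{-1}$ on $V_j$, and gives the upper
bound for correlations.

Let $f\neq0$ be a form of degree $j$, for instance $s_j$. By Proposition
\ref{weight} and Lemma \ref{growth}, $f\in V_j$. Consider the orthogonal
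projection
$$
Q\phi=\frac1{N\pi}\int_0^{N\pi}e^{iw\theta}\,\phi\circ r_\theta\,d\theta .
$$
It fixes $f$. For $z=e^{-2i\theta}\tanh t$ we have $P^tr_\theta x=r_\theta x_z$,
so Proposition \ref{weight} gives
$$
e^{iw\theta}f(P^tr_\theta x)=f(x_z)=(\cosh t)^{-w}F(e^{-2i\theta}\tanh t).
$$
The mean of $F$ over a circle centred at the origin is $F(0)=f(x)$. Hence
\begin{equation}
\label{mean}
Q(f\circ P^t)=(\cosh t)^{-w}f .
\end{equation}
Taking the scalar product with $f$, we obtain (\ref{cosh}).

It remains to pass to compactly supported observables. Every $h\in G$ can be
written as $r_\alpha P^tr_\beta$, so by (\ref{mean}) the function $Q(f\circ h)$
is a multiple of $f$. Take a smooth probability density $\chi$ on $G$, supported
near the identity, and set
$$
A\phi=Q\int_G\chi(h)\,\phi\circ h\,dh .
$$
Then $Af=cf$, and $c\neq0$ if the support of $\chi$ is small. The operator $A$
preserves $V_j$ and the space of smooth compactly supported functions. It is
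bounded from $L_2$ to the Sobolev space of order $2$.

Choose smooth compactly supported $\phi_k\in V_j$ converging to $f/c$ in $L_2$.
Then $\|A\phi_k-f\|_2\to0$. By Lemma \ref{decay},
$$
\sup_{t\geq0}\;e^{wt}\,|C_t(A\phi_k,A\phi_k)-C_t(f,f)|\longrightarrow0 .
$$
Together with (\ref{cosh}), this shows that $C_t(A\phi_k,A\phi_k)$ is not
$o(e^{-wt})$ when $k$ is large. Theorem \ref{exact} is thus reduced to the two
lemmas.

\subsection{The size of the roots.}

We prove Lemma \ref{growth}. The open balls of radius $\ell/2$ about the zeros of
$\omega$ are disjoint embedded cones. The hyperelliptic involution rotates the
cone if there is one zero, and exchanges the cones if there are two. In both
cases the image on the sphere is an embedded cone of angle $N\pi$ about infinity
which contains no root of $p$.

Parametrize this cone by a coordinate $\zeta$ in which the quadratic differential
is $(d\zeta^{N/2})^2$. Then $\zeta$ ranges over the disc of radius
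$R=(\ell/2)^{2/N}$, and $\xi$ is a univalent function of $\zeta$ with
$$
\xi=\frac c\zeta+O(1),\qquad |c|=(2/N)^{2/N}\leq1 .
$$
By Koebe's theorem, the set of values omitted by such a function has diameter at
most $4|c|/R$. The roots of $p$ are omitted and have sum zero, so their moduli
are at most $4(\ell/2)^{-2/N}$. This gives the bound on $|f|$.

The integrability statements follow from the estimate
$\mu(\ell<\epsilon)=O(\epsilon^2)$ of Masur and Smillie \cite{ms}. \Endproof

\subsection{Decay of matrix coefficients.}

We prove Lemma \ref{decay}. The restriction on the Casimir operator used below
is part of the classical description of the unitary dual \cite{puk}. The passage
to a differential equation is Ratner's method \cite{ratner}.

By the direct integral decomposition and the Cauchy--Schwarz inequality, it is
enough to treat irreducible representations, with a constant depending only on
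$w$. Let $H,E_+,E_-$ be the standard basis of the Lie algebra, with
$P^t=\exp(tH)$, and put
$$
S=E_++E_-,\qquad\Theta=E_--E_+ .
$$
The Casimir operator
$$
H^2+2H+4E_-E_+=H^2+S^2-\Theta^2
$$
acts as a real scalar $s^2-1$, where $s$ is nonnegative or purely imaginary. We
claim that
\begin{equation}
\label{dich}
\text{either}\quad{\rm Re}\,s\leq1-w\quad\text{or}\quad s\geq1+w .
\end{equation}

Say that a vector has weight $a$ if $\Theta$ multiplies it by $ia$. All weights
lie in $w+2{\mathbb Z}$. The operator $H\mp iS$ sends a vector of weight $a$ to a
vector of weight $a\pm2$, and multiplies the square of its norm by
$(a\pm1)^2-s^2$. If the weight $w$ occurs, it follows that $s^2\leq(1-w)^2$. If
it does not occur, then there is a smallest weight above $w$ or a largest weight
below $w$. Call it $a$. In the first case $s=a-1\in\{1+w,3+w,\dots\}$, and in the
second $s=-a-1\in\{1-w,3-w,\dots\}$. This proves (\ref{dich}).

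Normalize $\|u\|_2=\|v\|_2=1$, and let $y(t)=\langle\sigma(P^t)u,v\rangle$. The
identity
$$
E_+=\frac{e^{-2t}\Theta-P^t\Theta P^{-t}}{2\sinh2t}
$$
shows that $\langle E_+\sigma(P^t)u,E_-v\rangle=O(e^{-2t})$ for $t\geq1$. Applying
the Casimir operator to $\sigma(P^t)u$, we get
$$
y''+2y'+(1-s^2)y=O(e^{-2t}).
$$
The function $Y=y'+(1+s)y$ therefore satisfies
$$
Y'+(1-s)Y=O(e^{-2t}).
$$
It is bounded by an absolute constant, because $|s|\cdot\|u\|=O(\|u\|_2)$.

In the first case of (\ref{dich}), integration from $t=1$ gives $Y=O(e^{-wt})$.
In the second, boundedness of $Y$ allows us to integrate from $+\infty$, which
gives $Y=O(e^{-2t})$. Finally, ${\rm Re}(1+s)\geq1>w$, so the equation
$y'+(1+s)y=Y$ yields $y=O(e^{-wt})$. All constants depend only on $w$. Lemma
\ref{decay} and Theorem \ref{exact} are proved. \Endproof

{\bf Remark.} The same proof works on the cover of $\Omega_m$ on which the roots
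of $p$ are labelled. There a single root is a form of degree one, so the equality
$\delta_j=2j/N$ holds for $j=1$ as well, and for all $m\geq4$.

\section{Proof of Theorem \ref{hyp}.}

\subsection{The balancing method.}

Ratios of forms of equal degree are rotation invariant functions on $\Hyp_m$. We
turn them into test functions by the method that Hersch \cite{hersch}, Yang and
Yau \cite{yy}, and Bourguignon, Li and Yau \cite{bly} devised for compact Riemann
surfaces and K\"ahler manifolds. Our discs are not compact, and the degree of a
map is replaced by the weight of the forms.

Let $\mu$ be any ergodic $\SL$-invariant probability measure on $\M$. A {\it
holomorphic system of rank $D$ and weight $w$} is a triple of rotation invariant
Borel functions
$$
Z:\M\to\C{\mathbb P}^{D-1},\qquad U:\M\to[-\infty,\infty),\qquad
\kappa:\M\to[0,\infty)
$$
with the following properties.
\begin{enumerate}
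\item For almost every $x$ there are a holomorphic map $F:\D\to\C^D$, not
identically zero, and a smooth function $\rho$ on $\D$, such that
$$
U(x_z)=\log|F(z)|^2-\rho(z),\qquad \Delta\rho(z)=\kappa(x_z),
$$
and $Z(x_z)=[F(z)]$ whenever $F(z)\neq0$.
\item The function $\max(U,0)$ is integrable, and $\int\kappa\,d\mu=w<\infty$.
\item The preimage under $Z$ of every hyperplane has measure zero.
\end{enumerate}

\begin{lemma}
\label{balance}
If there is a holomorphic system of rank $D$ and weight $w$, then
$$
\la_0+\la_1+\dots+\la_{D-1}\leq Dw .
$$
\end{lemma}

To derive Theorem \ref{hyp}, take a basis $f_1,\dots,f_{D(j)}$ of the forms of
degree $j$ and set
$$
Z=[f_1:\dots:f_{D(j)}],\qquad U=\log\sum_a|f_a|^2,\qquad\kappa=2j/N .
$$
At common zeros of the $f_a$, give $Z$ any fixed value. These functions are
invariant under all $r_\theta$, so they descend to $\Hyp_m$. Property 1 follows
from Proposition \ref{weight}, since $\Delta\log(1-|z|^2)=-1$. Property 2 follows
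from Lemma \ref{growth}. Property 3 holds because a nonzero form vanishes only on
a null set. Lemma \ref{balance} now gives (\ref{sum}).

The forms of degree $4$ are spanned by $s_2^2$ and $s_4$. Hence
$\la_1\leq16/N\leq16/(2g-1)$. This is less than $1/4$ for $g\geq33$, and then
Proposition \ref{gaprate} bounds the rate of mixing.

For the last assertion, take $j=\lfloor\epsilon N/4\rfloor$. By (\ref{sum}), at
least half of the numbers $\la_0,\dots,\la_{D(j)-1}$ do not exceed $\epsilon$.
Since $j\leq m+1$, the number $D(j)$ counts all partitions of $j$ with no part
equal to $1$. The Hardy--Ramanujan asymptotics give
$$
\log D(j)\sim\pi\sqrt{2j/3}\sim\pi\sqrt{\epsilon g/3},
$$
and $\pi/\sqrt3>1$.

We turn to the proof of Lemma \ref{balance}.

\subsection{The energy of a holomorphic system.}

Let $\Pi(x)=(\Pi_{ab}(x))$ be the matrix of the orthogonal projection of $\C^D$
onto the line $Z(x)$, and put
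$$
{\cal E}=\sum_{a,b}|\nabla\Pi_{ab}|^2 .
$$

\begin{proposition}
\label{energy}
We have $\int{\cal E}\,d\mu\leq w$.
\end{proposition}

\Proof Wherever $F(z)\neq0$,
\begin{equation}
\label{fs}
{\cal E}(x_z)=\Delta\log|F(z)|^2 .
\end{equation}
Indeed, neither side changes if $F$ is multiplied by a unitary matrix or by a
nonvanishing holomorphic function. We may thus assume that $F=(1,h)$, where the
vector function $h$ vanishes at the given point. Both sides are then equal to
$(1-|z|^2)^2|h'(z)|^2$.

For $c>0$, let $U_c=\max(U,-c)$. This function is integrable by Property 2. Along
a disc,
$$
U_c(x_z)=\max\left(\log|F(z)|^2,\ \rho(z)-c\right)-\rho(z).
$$
The maximum on the right is subharmonic, because $\kappa\geq0$. On the open set
where $U(x_z)>-c$, its Laplacian is given by (\ref{fs}). Hence the Laplacian of
$z\mapsto U_c(x_z)$ is, as a measure, at least
$({\cal E}\,{\bf 1}_{U>-c}-\kappa)(x_z)\,dA(z)$, where $dA$ is hyperbolic area.
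Green's formula in the disc $|z|<1/2$ gives
\begin{multline*}
\frac1{2\pi}\int_0^{2\pi}U_c(x_{e^{i\theta}/2})\,d\theta-U_c(x)\\
\geq\frac1{2\pi}\int_{|z|<1/2}\log\frac1{2|z|}\,
\left({\cal E}\,{\bf 1}_{U>-c}-\kappa\right)(x_z)\,dA(z).
\end{multline*}

Integrate over $x$, recalling that each map $x\mapsto x_z$ preserves $\mu$. The
left side gives zero. The right side gives a positive multiple of
$\int_{U>-c}{\cal E}\,d\mu-w$. Since $U>-\infty$ almost everywhere, the
Proposition follows on letting $c\to\infty$. \Endproof

The map $[F]$ extends holomorphically across the zeros of $F$. So the bounded
functions $\Pi_{ab}$ are smooth along almost every orbit, after a change on a
null set. By Proposition \ref{energy}, their first derivatives are in $L_2$. They
are therefore $C^1$ vectors of the representation, and lie in the domain of the
quadratic form of the foliated Laplacian.

\subsection{From the energy to the eigenvalues.}

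Applying a matrix $B\in SL(D,\C)$ to $Z$ and $F$ changes $U$ by a bounded
function, and produces another holomorphic system of the same weight. As in
\cite{bly}, we can choose $B$ so that the new system satisfies
\begin{equation}
\label{balanced}
\int\Pi\,d\mu=\frac1D\,{\rm Id}.
\end{equation}

To see this, let $\hat Z(x)$ be a unit vector in the line $Z(x)$, and consider
the continuous function
$$
\Psi(B)=\int\log|B\hat Z|\,d\mu .
$$
By Property 3 and compactness, there is $\epsilon\in(0,1)$ such that
$$
\mu\left(|\langle\hat Z,v\rangle|<\epsilon\right)\leq\frac1{2D}
$$
for all unit vectors $v$. Take for $v$ the unit vector most expanded by $B$. Then
$|B\hat Z|\geq\epsilon\|B\|$ outside a set of measure at most $1/(2D)$. Also,
$|B\hat Z|\geq\|B\|^{1-D}$ everywhere. It follows that
$$
\Psi(B)\geq\frac12\log\|B\|+\log\epsilon ,
$$
so $\Psi$ attains its minimum. At a minimum, the derivative along every traceless
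Hermitian matrix vanishes, and this is (\ref{balanced}).

We now average the variational principle over the functions $\Pi_{ab}$, in the
spirit of \cite{kroger}. Define a positive operator of finite rank by
$$
Ru=\sum_{a,b}\langle u,\Pi_{ab}\rangle\,\Pi_{ab}.
$$
Its kernel is $\tr(\Pi(x)\Pi(y))$. The kernel is symmetric and nonnegative, and
by (\ref{balanced}) its integral in either variable is $1/D$. Schur's test gives
$\|R\|\leq1/D$.

Let $E(\cdot)$ be the spectral resolution of the foliated Laplacian, and set
$$
\nu(I)=\sum_{a,b}\|E(I)\Pi_{ab}\|^2=\tr(E(I)R).
$$
This is a probability measure on $[0,\infty)$, because $\sum|\Pi_{ab}|^2=1$. Its
mean is $\int{\cal E}\,d\mu$. If $t<\la_k$, then $E([0,t])$ has rank at most $k$,
and so $\nu([0,t])\leq k/D$. Thus, for every $t\geq0$,
$$
\nu((t,\infty))\geq\frac1D\,\#\{k\;|\;0\leq k<D,\ \la_k>t\}.
$$
Integrating in $t$ and using Proposition \ref{energy}, we arrive at
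$$
\frac{\la_0+\dots+\la_{D-1}}D\leq\int{\cal E}\,d\mu\leq w .
$$
Lemma \ref{balance} and Theorem \ref{hyp} are proved. \Endproof

\section{Proof of Theorem \ref{punct}.}

\subsection{Reduction to estimates on Lyapunov exponents.}

Let $\mu$ be an ergodic $\SL$-invariant probability measure on a stratum of
quadratic differentials of genus $g$. Denote by $\Lambda^+$ the sum of the $g$
largest Lyapunov exponents of the Kontsevich--Zorich cocycle on the first
cohomology of the underlying closed surface. The next lemma bounds the spectrum
by this sum, whatever the stratum and the measure.

\begin{lemma}
\label{lyap}
For each $g\geq1$ there is a constant $K_g$, depending only on $g$, with the
following property. If the underlying closed Riemann surface is not the same for
$\mu$-almost all points, then
$$
\la_k\leq K_g\,k\,\Lambda^+\qquad\text{for all }k\geq1 .
$$
One can take $K_1=96$.
\end{lemma}

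\Proof Fix a symplectic basis in the homology of $x$, and let $\tau(z)$ be the
period matrix of the surface underlying $x_z$. It is holomorphic in $z$. The
Kontsevich--Forni formula \cite{forni, fmz} states that
$$
-\Delta\log\det{\rm Im}\,\tau(z)=\kappa_0(x_z),\qquad
\int\kappa_0\,d\mu=\Lambda^+,
$$
where $\kappa_0$ is a bounded, nonnegative, rotation invariant function.

The line bundle of Siegel modular forms is ample on the Satake compactification
\cite{baily}. So there is an even weight $b$, depending only on $g$, for which
the cusp forms have no common zero and separate the principally polarized abelian
varieties of dimension $g$. For $g=1$ we can take $b=24$. By Torelli's theorem
and our hypothesis, there are two cusp forms $f_0,f_1$ of weight $b$ such that no
nontrivial linear combination of them vanishes $\mu$-almost everywhere.

Each such combination in fact vanishes only on a null set. Otherwise, by Fubini's
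theorem and analyticity, it would vanish identically on the discs of a set of
points of positive measure, and then almost everywhere by ergodicity. Factoring
into linear forms, we see that every nonzero homogeneous polynomial in $f_0,f_1$
vanishes only on a null set.

Let $r=2k-1$. Let $F(z)\in\C^{r+1}$ have the coordinates $f_0^af_1^{r-a}$, for
$0\leq a\leq r$, evaluated at $\tau(z)$. Put
$$
\rho(z)=-rb\,\log\det{\rm Im}\,\tau(z).
$$
By modularity, $Z=[F]$ and $U=\log|F|^2-\rho$ depend only on the Riemann surface.
Cusp forms have bounded Petersson norm, so $U$ is bounded above. We have obtained
a holomorphic system of rank $2k$ and weight $rb\Lambda^+$. By Lemma
\ref{balance},
$$
k\la_k\leq\la_k+\dots+\la_{2k-1}\leq2k(2k-1)\,b\,\Lambda^+ .
$$
The Lemma holds with $K_g=4b$. \Endproof

For the principal stratum $\Q(1^{4g-4+n},-1^n)$ of fixed genus $g\geq1$, the
hypothesis of Lemma \ref{lyap} is clearly satisfied. Chen, M\"oller and Sauvaget
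(\cite{cms}, Corollary 1.7), confirming a conjecture of Fougeron \cite{fougeron},
proved that $\sqrt n\,\Lambda^+$ has a finite limit as $n\to\infty$. This gives
the bound on $\la_k$ in Theorem \ref{punct} for $g\geq1$.

\subsection{Strata of genus zero.}

Let $\M=\Q(d_1,\dots,d_q)$ have genus zero and $n\geq5$ simple poles, numbered so
that $d_1=\dots=d_4=-1$. To each point of $\M$ assign its double cover branched
at these four poles, rescaled to area one. This is an equivariant map to a
stratum of genus one. Let $\mu'$ be the image of $\mu$.

The representation $L_2(\mu')$ embeds in $L_2(\mu)$, so
$\la_k(\mu)\leq\la_k(\mu')$. The cross-ratio of the four poles is a nonconstant
holomorphic function on the stratum, so Lemma \ref{lyap} applies to $\mu'$. We
need the exponent of $\mu'$. For the principal strata it was found by Delecroix
and Zorich \cite{dz}, and we follow their method.

\begin{proposition}
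\label{formula}
Let $S_u$ be a random subset of $\{5,\dots,q\}$ which contains each index
independently with probability $u$. Then
$$
\Lambda^+(\mu')=\int_0^1{\mathbb P}\Big(\sum_{i\in S_u}d_i=0\Big)\,du
\leq\frac2{\sqrt{n-4}} .
$$
\end{proposition}

\Proof We may label the zeros too. We use two published results.

First, the formula of Eskin, Kontsevich and Zorich (\cite{ekz}, Theorem 2) states
that an affine invariant measure on a stratum of quadratic differentials with
singularities of orders $d_i$ satisfies
\begin{equation}
\label{ekz}
\Lambda^+=\frac1{24}\sum_i\frac{d_i(d_i+4)}{d_i+2}+\frac{\pi^2}3\,c_{area},
\end{equation}
where $c_{area}$ is the area Siegel--Veech constant. In genus zero the left side
is $0$. The regularity assumption made in \cite{ekz} always holds \cite{amy}.

Second, a cylinder on a surface of $\M$ divides the singularities into two
complementary sets, and the orders in each set add up to $-2$. By the formulas of
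Athreya, Eskin and Zorich (\cite{aez}, Section 4), the cylinders that induce a
given such partition, with parts of sizes $a$ and $q-a$, contribute to
$c_{area}(\M)$ the amount
\begin{equation}
\label{aez}
\frac1{2\pi^2}\cdot\frac{(a-2)!\,(q-a-2)!}{(q-3)!}.
\end{equation}

Let $B\subset\{1,2,3,4\}$ have two or four elements, and let $\Lambda_B$ be the
value of $\Lambda^+$ for the double covers branched over $B$. Let $c_B$ be the
total contribution (\ref{aez}) of the partitions that cut $B$ into two sets of
odd size. A cylinder inducing such a partition lifts to one cylinder of twice the
circumference, and its contribution to $c_{area}$ is halved. Any other cylinder
lifts to two copies, and its contribution is doubled.

The singularities outside $B$ are duplicated on the cover. The poles in $B$, each
of which contributes $-1/8$ to (\ref{ekz}), become regular points. Subtracting
twice the formula (\ref{ekz}) for $\M$ from the formula for the covers, we get
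$$
\Lambda_B=\frac{|B|}4-\frac{\pi^2}2\,c_B .
$$
If $|B|=2$, the cover has genus zero, and so $c_B=1/\pi^2$.

Let $c'$ and $c''$ be the total contributions of the partitions that cut
$\{1,2,3,4\}$ as $1+3$ and as $2+2$, respectively. Summing over the six pairs $B$
gives $3c'+4c''=6/\pi^2$. Therefore
$$
\Lambda^+(\mu')=1-\frac{\pi^2}2\,c'=\frac{2\pi^2}3\,c'' .
$$
The three ways of pairing the four poles contribute equally to $c''$. The
partitions that separate $\{1,2\}$ from $\{3,4\}$ correspond to the subsets
$S\subset\{5,\dots,q\}$ with $\sum_{i\in S}d_i=0$. By (\ref{aez}),
$$
\Lambda^+(\mu')=\sum_S\frac{|S|!\,(q-4-|S|)!}{(q-3)!}
=\int_0^1\sum_Su^{|S|}(1-u)^{q-4-|S|}\,du ,
$$
which is the stated identity.

For the inequality, condition on the indices in $S_u$ that are not poles. The
number of poles in $S_u$ is binomial with parameters $n-4$ and $u$, and it must
take one prescribed value. For $|\theta|\leq\pi$ we have
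$$
|1-u+ue^{i\theta}|^2=1-4u(1-u)\sin^2(\theta/2)\leq e^{-4u(1-u)\theta^2/\pi^2}.
$$
Hence the probability of any one value is at most
$$
\frac1{2\pi}\int_{-\pi}^{\pi}|1-u+ue^{i\theta}|^{n-4}\,d\theta
\leq\sqrt{\frac{\pi}{8(n-4)\,u(1-u)}} .
$$
The integral of the right side over $u$ is $\pi^{3/2}/\sqrt{8(n-4)}$, which is
less than $2/\sqrt{n-4}$. \Endproof

Lemma \ref{lyap} and Proposition \ref{formula} show that every stratum of genus
zero with $n\geq5$ simple poles satisfies
$$
\la_k\leq\frac{192\,k}{\sqrt{n-4}} .
$$
In every genus, the bound on the rate of mixing now follows from Proposition
\ref{gaprate}. This finishes the proof of Theorem \ref{punct}.

\end{document}
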